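# Ergodicity with rate of convergence for singular Kolmogorov equations of arbitrary order of degeneracy, and thermalization of $N$ particles through a single one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a method for proving ergodicity with a rate of convergence for Kolmogorov operators with singular coefficients and arbitrary order of degeneracy. For diffusions with a Gibbs invariant measure and real-analytic, globally subanalytic data, Hörmander's bracket condition alone implies convergence at a stretched exponential rate. In the first application we show that a heat bath attached to one particle thermalizes a Newtonian system of any number of Lennard-Jones or Coulomb particles, from every initial state, at such a rate. For the periodic Lennard-Jones system the relaxation is no faster than $e^{-C\sqrt t}$ as soon as one particle has no heat bath. In the second application the thermostatted particle has a soft core. We then obtain matching bounds of the form $e^{-c\sqrt t}$ for every particle number, density and temperature, and the optimal weight in the $L^2$ ergodic theorem.

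## 1. Introduction

The relaxation of Langevin dynamics with singular interactions is well understood when every particle is coupled to a heat bath. Conrad and Grothaus [CG10] proved ergodicity with a rate for Lennard-Jones type potentials, and Grothaus and Stilgenbauer [GS15] turned the argument into an abstract method. Exponential convergence was obtained later by Lyapunov functions and weighted hypocoercivity [HeM19, LM20, BGH21, CHSG22]; see also [CGP26]. These equations have order of degeneracy one: the noise acts on all velocities, and one commutator reaches all positions. The method of [GS15] is restricted to this case, as is the hypocoercivity scheme of [DMS15].

A physical heat bath acts on only a small part of a system, and the Hamiltonian dynamics has to do the rest. Rates for such models are known for networks with smooth potentials whose coupling dominates the pinning [EPR99, EH00, RT02, CEHR18]. Without that assumption, energy can be trapped in fast oscillations. Rates have then been found for chains of three or four sites, by Lyapunov functions built for each model [HM09, CEP15, CE16, CP17]. As noted in [CEHR18], the results for singular interactions put heat baths on all particles. To our knowledge no rate is known for a Lennard-Jones or Coulomb system in which only some particles are thermostatted.

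In this article we remove the restriction on the order of degeneracy. We do not construct a Lyapunov function. Instead we solve one underdetermined first order differential inequality, with one unknown for each vector field in the generator. Its leading part is linear and can be solved by expanding commutators. Its error terms are quadratic, so they become harmless once the solution carries a sufficiently negative power of the energy. The method thus gives a stretched exponential rate without any analysis of the motion at high energy. With better multipliers it gives sharp exponents.

Several ingredients come from earlier work. Our multiplier $\psi_0$ plays the role of the modified norms of [Vil09, DMS15]. Time-integrated estimates for kinetic equations are used in [AAMN24], and the passage from weighted inequalities to subexponential rates follows [RW01, GW19]. Bracket conditions with polynomial bounds appear in [EH00]. Solving underdetermined equations by differential operators is an idea of Gromov [Gro86]. Our virial function is a smoothed version of one in [LM20]. The lower bound combines classical averaging, in the spirit of [HM09, CP17], with the Donsker–Varadhan functional [DV75].

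Unlike the works on networks, we need an explicit invariant measure, so all heat baths have the same temperature. Our constants are not explicit and depend on the number of particles.

Section 2 presents the method and its two applications. Section 3 contains all proofs. The main results are the following.

- A criterion for ergodicity with rate of convergence at any order of degeneracy (Theorem 2.1). For real-analytic, globally subanalytic data it follows from Hörmander's condition alone (Theorem 2.3).
- Stretched exponential thermalization of $N$ singularly interacting particles through a single particle (Theorem 2.5).
- The failure of exponential relaxation for the periodic Lennard-Jones system unless all particles are thermostatted (Theorem 2.6).
- The exact exponent $1/2$, for every $N$, when the thermostatted particle has a soft core (Theorem 2.8).

## 2. Overview of the results

### 2.1. The abstract ergodicity method

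Let $\mathbb T=\mathbb R/\ell\mathbb Z$ with $\ell>0$. Let $E$ be a connected open subset of $\mathbb T^{n_1}\times\mathbb R^{n_2}$, and let $H\colon E\to[1,\infty)$ be smooth with compact sublevel sets. A smooth function or vector field on $E$ is called *moderate* if it and each of its derivatives are bounded by $CH^K$, where $C$ and $K$ may depend on the derivative. Moderate functions may blow up at $\partial E$. The letters $c,C,K$ denote positive constants that may change from line to line.

**The analytic dynamics (A).**

- **(A1)** $H$ is moderate, and the volume of $\{H\le R\}$ grows at most polynomially in $R$.

Let $\mu$ be the probability measure proportional to $e^{-H}\,dz$, and write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$. The formal adjoint of a vector field $Y$ in $L^2(\mu)$ is $Y^*g=-e^{H}\operatorname{div}(e^{-H}gY)$.

- **(A2)** $X_0,\dots,X_m$ are moderate vector fields, $X_0^*=-X_0$, and
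$$L=X_0-\sum_{i=1}^m X_i^*X_i .$$

**The stochastic dynamics (S).** The diffusion $(Z_t)$ generated by $L$ does not explode from any starting point in $E$, and it leaves $\mu$ invariant.

We write $P_t$ for its semigroup, $\mathbb P$ for its stationary law, and $\mathcal E(u)=\sum_{i\ge1}\|X_iu\|^2$. Put
$$\mathcal B_1=\{X_1,\dots,X_m\},\qquad \mathcal B_{r+1}=\mathcal B_r\cup\{[X_i,Y]:0\le i\le m,\ Y\in\mathcal B_r\}.$$

**Assumption (E1)** (Bracket condition). At each point of $E$ the fields in $\bigcup_r\mathcal B_r$ span the tangent space.

**Assumption (E2)** (Multipliers of order $M\ge0$). There are moderate functions $\psi_0,\dots,\psi_m$, with $\psi_0$ bounded, and $c>0$ such that outside a compact set
$$\sum_{i=0}^m X_i^*\psi_i\ \ge\ c\Big(H^{-M}+\sum_{i=1}^m\big(\psi_i^2+|X_i\psi_0|^2\big)\Big).$$

**Theorem 2.1.** *Assume (A), (S), (E1) and (E2), and let $\kappa=1/(M+1)$. There are $c,C>0$ such that the following holds for all $t>0$.*

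*(i) For every bounded measurable $f$,*
$$\|P_tf-\mu(f)\|\le Ce^{-ct^\kappa}\|f\|_\infty .$$

*(ii) For every compact $\mathcal K\subset E$ there is $C_{\mathcal K}$, independent of $t$, with*
$$\sup_{z\in\mathcal K}\|P_t(z,\cdot)-\mu\|_{\rm TV}\le C_{\mathcal K}\,e^{-ct^\kappa}.$$
*In particular, $\mu$ is the only invariant probability measure.*

*(iii) For every $f$ with $H^{M/2}f\in L^2(\mu)$,*
$$\Big\|\frac1t\int_0^tf(Z_s)\,ds-\mu(f)\Big\|_{L^2(\mathbb P)}\le \frac{C}{\sqrt t}\,\|H^{M/2}f\|. \tag{2.1}$$

For $M=0$, (2.1) is an estimate of the type proved in [GS15]. Theorem 2.6 will show that the weight cannot be removed at higher order of degeneracy.

The main point of the method is that (E2) follows from a quantitative form of (E1).

**Assumption (E3)** (Moderate nondegeneracy). For some $K$ we have $|\nabla H|\ge H^{-K}$ outside a compact set. For some $r$, each coordinate vector field is a linear combination of the fields in $\mathcal B_r$ with moderate coefficients.

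**Proposition 2.2.** *Conditions (A) and (E3) imply (E1), and they imply (E2) for all sufficiently large $M$.*

A set or function is called *tame* if it is globally subanalytic; see Section 3.1. The tame functions include the semialgebraic functions, the real-analytic functions on a torus, and their sums, products, quotients and compositions.

**Theorem 2.3.** *Let $H\colon E\to[1,\infty)$ have compact sublevel sets, and let $H,X_0,\dots,X_m$ be real-analytic on $E$ and tame, with $X_0^*=-X_0$. Assume (S) and the bracket condition (E1). Then (A) and (E3) hold. Hence the conclusions of Theorem 2.1 hold for some $M<\infty$.*

**Remark 2.4.** Theorem 2.3 assumes no Poincaré inequality, Hessian bound or Lyapunov function, and no bound on the length of the brackets. By (i), an initial law $\nu\le e^R\mu$ satisfies $\|\nu P_t-\mu\|_{\rm TV}\le Ce^{R-ct^\kappa}$. So a state of energy $R$, prepared with an uncertainty as small as $e^{-R}$, thermalizes in a time polynomial in $R$.

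### 2.2. Application to singular $N$-particle systems with one thermostatted particle

Let $d,N\ge2$, and let $\mathbb X$ be $\mathbb R^d$ or $\mathbb T^d$. We call $V$ a *singular pair potential of order $s>0$* if it is even, bounded below, real-analytic and tame on $\mathbb X\setminus\{0\}$, and near the origin
$$V(y)=\varphi(|y|)+\text{(a real-analytic function)}.$$
Here $\varphi$ is a finite linear combination of rational powers, and $\varphi(\rho)\sim a\rho^{-s}$ as $\rho\to0$ for some $a>0$. On the torus, tameness follows from the other requirements. Examples are the Lennard-Jones potential, the repulsive Coulomb potential for $d\ge3$, and their periodic versions for $d=3$.

Consider the potential
$$\Phi(x)=\sum_{j=1}^NU(x_j)+\sum_{j=2}^NW(x_1-x_j)+\sum_{2\le i<j\le N}V(x_i-x_j).$$

**Conditions on the potential.**

- **(C0)** $V$ is a singular pair potential. $U$ is real-analytic and tame on $\mathbb X$, and it tends to $+\infty$ at infinity if $\mathbb X=\mathbb R^d$.
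- **(C1)** $W$ is a singular pair potential, for instance $W=V$.

Fix $\alpha,\beta>0$ and a set $\mathcal T\subset\{1,\dots,N\}$ of thermostatted particles with $1\in\mathcal T$. The main case is $\mathcal T=\{1\}$. On $E=\{\Phi<\infty\}\times\mathbb R^{dN}$ we study
$$dx_j=v_j\,dt,\qquad dv_j=-\nabla_{x_j}\Phi\,dt+\mathbf 1_{\{j\in\mathcal T\}}\Big(-\alpha v_j\,dt+\sqrt{2\alpha/\beta}\;dB_j\Big), \tag{2.2}$$
where the $B_j$ are independent Brownian motions in $\mathbb R^d$. Rescaling time, velocities and $\Phi$, we take $\beta=1$. Adding constants, we take $V,W\ge0$ and $U\ge1$. Then $H=\frac12|v|^2+\Phi(x)$, and $\mu$ is the Gibbs measure.

**Theorem 2.5.** *Assume (C0) and (C1). There is $M<\infty$ such that the dynamics (2.2) satisfies (i)–(iii) of Theorem 2.1. In particular, for $\mathcal T=\{1\}$ its law converges to the Gibbs measure from every initial state, at a stretched exponential rate.*

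The stretched exponential is not an artifact of the method.

**Theorem 2.6.** *Let $\mathbb X=\mathbb T^d$ and $\mathcal T\ne\{1,\dots,N\}$. Assume (C0), and let $W$ be a singular pair potential or an even real-analytic function on $\mathbb T^d$. Suppose that each singular potential acting between a particle in $\mathcal T$ and a particle outside $\mathcal T$ has order $s>1$. Then for all large $t$
$$\sup_{\|f\|_\infty\le1}\|P_tf-\mu(f)\|_{L^1(\mu)}\ \ge\ e^{-C\sqrt t},$$
and (2.1) is false for every $M<1$.*

**Remark 2.7.** The Lennard-Jones potential has order $12$. Removing the heat bath from just one particle of the periodic Lennard-Jones system therefore destroys exponential $L^2$ convergence. It also destroys the unweighted ergodic estimate of [CG10, GS15]. The slow states are those in which the particles outside $\mathcal T$ stream rapidly along a coordinate axis.

### 2.3. Application to a soft Brownian particle in a singular fluid

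We now let $\mathbb X=\mathbb T^d$ and $\mathcal T=\{1\}$. The fluid particles $2,\dots,N$ still interact singularly, but (C1) is replaced by the following condition.

- **(C1)′** $W$ is even and real-analytic on $\mathbb T^d$, and its Fourier coefficients satisfy $\widehat W(k)\neq0$ for all $k\in\mathbb Z^d$ with $0<|k|_\infty\le N-1$.

Periodized Gaussians satisfy (C1)′. For $d\le5$ and all small $a>0$, so does the periodized soft-core Lennard-Jones potential $(|y|^2+a^2)^{-6}-(|y|^2+a^2)^{-3}$. Indeed, $a^{12-d}\widehat W(k)$ has a positive limit as $a\to0$.

**Theorem 2.8.** *Assume (C0) and (C1)′. For all $d,N\ge2$ and $\ell,\alpha,\beta>0$, the conclusions of Theorem 2.1 hold with $M=1$. This is optimal: for all large $t$,
$$e^{-C\sqrt t}\ \le\ \sup_{\|f\|_\infty\le1}\|P_tf-\mu(f)\|\ \le\ e^{-c\sqrt t},$$
and the weight $H^{1/2}$ in (2.1) cannot be replaced by a smaller power of $H$.*

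**Remark 2.9.** The exponent does not depend on $N$, although the length of the brackets needed in (E1) grows with $N$. For the periodic Lennard-Jones system with $W=V$ and $\mathcal T=\{1\}$, Theorems 2.5 and 2.6 place the optimal exponent in $(0,\frac12]$. We do not determine it. In that case particle 1 can be enclosed by a tight cluster of other particles, and Step 2 of Section 3.4 does not apply.

## 3. Definitions and proofs

### 3.1. Basics about hypoelliptic diffusions and tame functions

Assume (A), (S) and (E1). By (A1), $\mu(H>R)\le Ce^{-3R/4}$, so moderate functions lie in $L^p(\mu)$ for all $p<\infty$. For $f\in C_b(E)$ and $g\in C_b(E)\cap C^\infty(E)$ put
$$u_t=P_tf+\int_0^tP_sg\,ds. \tag{3.1}$$
Since the coefficients are smooth and the process does not explode, $u$ is continuous on $[0,\infty)\times E$ and solves $(\partial_t-L)u=g$ in distributions. By Hörmander's theorem [Hör67], $\partial_t-L$ is hypoelliptic, so $u$ is smooth for $t>0$. Hypoellipticity and the closed graph theorem also give the following fact.

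- **(H)** On the space of solutions of $(\partial_t-L)u=0$ in an open subset of $\mathbb R\times E$, the topologies of $L^2_{\rm loc}$ and $C^\infty$ coincide.

**Lemma 3.1.** *The function (3.1) satisfies
$$\|u_T\|^2+2\int_0^T\mathcal E(u_t)\,dt=\|f\|^2+2\int_0^T(g,u_t)\,dt. \tag{3.2}$$
If $\psi_0,\dots,\psi_m$ are moderate and $\psi_0$ is bounded, then*
$$\begin{aligned}\int_0^T\mu\Big(u_t^2\sum_{i=0}^mX_i^*\psi_i\Big)dt={}&\mu(\psi_0u_T^2)-\mu(\psi_0f^2)-2\int_0^T\mu(\psi_0gu_t)\,dt\\&+2\sum_{i=1}^m\int_0^T\mu\big(\psi_0|X_iu_t|^2+(\psi_i+X_i\psi_0)\,u_tX_iu_t\big)\,dt.\end{aligned}\tag{3.3}$$

*Proof.* Let $\chi_R=\chi(H/R)$, where $\chi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The derivatives of $\chi_R$ vanish on $\{H<R\}$ and are bounded by powers of $H$, uniformly in $R\ge1$. Integrate the identity
$$(\partial_t-L)u^2=2gu-2\sum_{i\ge1}|X_iu|^2$$
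against $\chi_R\,d\mu\,dt$, and move $L$ onto $\chi_R$. As $u$ is bounded on $[0,T]\times E$, that term tends to zero when $R\to\infty$. Monotone convergence gives (3.2).

For compactly supported $\psi_i$, (3.3) follows from
$$\frac{d}{dt}\mu(\psi_0u^2)=\mu(u^2X_0^*\psi_0)-2\sum_{i\ge1}\mu\big(X_iu\,X_i(\psi_0u)\big)+2\mu(\psi_0gu)$$
and $\mu(u^2X_i^*\psi_i)=2\mu(\psi_iuX_iu)$. In general we apply this to $\chi_R\psi_i$ and use dominated convergence, which (3.2) permits. ∎

The *globally subanalytic* sets form the smallest class that contains the semialgebraic sets and the graphs of real-analytic functions restricted to compact boxes, and that is closed under Boolean operations, products and projections. A function is tame if its graph belongs to this class, where $\mathbb T$ is identified with $[0,\ell)$. Derivatives of tame functions are tame, and so are their suprema over tame families of sets. We use three standard facts [DM96].

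- **(T1)** A tame subset of $\mathbb R$ is a finite union of points and intervals.
- **(T2)** A tame function on a half-line grows at most polynomially at infinity.
- **(T3)** A tame set is a finite union of connected tame real-analytic submanifolds. A tame subset with empty interior in such a manifold has smaller dimension.

### 3.2. Proofs to Section 2.1 (The abstract method)

Write $\|u\|_*=\|H^{-M/2}u\|$. We first treat bounded energies.

**Lemma 3.2.** *Let $\mathcal K\subset E$ be compact and $\varepsilon>0$. There is $C_\varepsilon$ such that all $f\in C_b(E)$ with $\mu(f)=0$ satisfy*
$$\|\mathbf 1_{\mathcal K}P_1f\|^2\le\int_0^2\big(C_\varepsilon\,\mathcal E(P_sf)+\varepsilon\|P_sf\|_*^2\big)\,ds .$$

*Proof.* Otherwise there are mean zero solutions $u^n_s=P_sf_n$ with
$$\|\mathbf 1_{\mathcal K}u^n_1\|=1,\qquad\int_0^2\mathcal E(u^n_s)\,ds\to0,\qquad\int_0^2\|u_s^n\|_*^2\,ds\le\frac1\varepsilon .$$
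By (H), a subsequence converges in $C^\infty((0,2)\times E)$ to a solution $u$ with $\|\mathbf 1_{\mathcal K}u_1\|=1$. It satisfies $X_iu=0$ for $i\ge1$, and hence $(\partial_t-X_0)u=0$. So every field in $\bigcup_r\mathcal B_r$ annihilates $u$. By (E1) and connectedness, $u$ is constant.

Moreover $H^{-M/2}u^n\to H^{-M/2}u$ weakly in $L^2(ds\otimes\mu)$. Testing against $H^{M/2}$ shows that $u$ has mean zero. Thus $u=0$, a contradiction. ∎

**Proposition 3.3.** *Under the assumptions of Theorem 2.1 there is $C_0$ such that, whenever $\mu(f)=\mu(g)=0$ in (3.1),*
$$\int_0^T\|u_t\|_*^2\,dt\le C_0\big(\|f\|^2+T\|H^{M/2}g\|^2\big)\qquad\text{for all }T>0. \tag{3.4}$$

*Proof.* Denote the left side by $\Lambda$, and put $\mathcal D=\|f\|^2+2\int_0^T\mu(|gu_t|)\,dt$. By (3.2), both $\sup_{t\le T}\|u_t\|^2$ and $\int_0^T\mathcal E(u_t)\,dt$ are at most $\mathcal D$.

Insert (E2) into (3.3). With the constant $c$ from (E2),
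$$2\,|(\psi_i+X_i\psi_0)\,uX_iu|\le c\,(\psi_i^2+|X_i\psi_0|^2)\,u^2+\frac2c\,|X_iu|^2 .$$
The first term on the right is absorbed. So there are a compact set $\mathcal K$ and a constant $C_1$ with
$$\Lambda\le C_1\mathcal D+C_1\int_0^T\|\mathbf 1_{\mathcal K}u_t\|^2\,dt. \tag{3.5}$$

Next, $u_{t+s}=P_su_t+\rho_s$ with $\rho_s=\int_0^sP_\sigma g\,d\sigma$. We have $\|\rho_s\|\le s\|g\|$, and (3.2) gives $\int_0^2\mathcal E(\rho_s)\,ds\le2\|g\|^2$. Lemma 3.2, applied to $u_t$, therefore yields
$$\|\mathbf 1_{\mathcal K}u_{t+1}\|^2\le4\int_t^{t+2}\big(C_\varepsilon\,\mathcal E(u_s)+\varepsilon\|u_s\|_*^2\big)\,ds+C_\varepsilon'\|g\|^2 .$$
We integrate over $t\in[0,T-2]$. On the remaining set of times, whose length is at most $2$, we use $\|u_t\|^2\le\mathcal D$. This gives
$$\int_0^T\|\mathbf 1_{\mathcal K}u_t\|^2\,dt\le 8\varepsilon\Lambda+C_\varepsilon''\big(\mathcal D+T\|g\|^2\big).$$
With $\varepsilon=1/(16C_1)$, (3.5) becomes $\Lambda\le C(\mathcal D+T\|g\|^2)$. Since $\mathcal D\le\|f\|^2+2\sqrt{T\Lambda}\,\|H^{M/2}g\|$, the claim follows. ∎

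*Proof of Theorem 2.1.* (i) By approximation, centering and scaling, we may take $f$ continuous with $\mu(f)=0$ and $|f|\le1$. The norm of $u_t=P_tf$ is nonincreasing. So (3.4) with $g=0$ gives, for all $R\ge1$,
$$\|u_{s+T}\|^2\le\frac1T\int_s^{s+T}\|u_t\|^2\,dt\le\frac{C_0R^M}{T}\|u_s\|^2+\mu(H>R).$$
Take $T=2C_0R^M$ and iterate. Then $\|u_t\|^2\le2^{-\lfloor t/T\rfloor}+2\mu(H>R)$. For $t\ge1$ the choice $R=t^\kappa$ proves (i).

(ii) Let $f$ be continuous with $|f|\le1$, and let $t\ge2$. By (H) and invariance under time translation,
$$\sup_{\mathcal K}|P_tf-\mu(f)|^2\le C_{\mathcal K}\int_{t-1}^{t+1}\|P_sf-\mu(f)\|^2\,ds .$$
Now use (i) and take the supremum over $f$.

(iii) By density we may take $f\in C_c^\infty(E)$. Let $g=f-\mu(f)$ and $u_s=\int_0^sP_\sigma g\,d\sigma$. Stationarity and (3.4), with initial value zero, give
$$\mathbb E\Big[\Big(\int_0^tg(Z_s)\,ds\Big)^2\Big]=2\int_0^t(g,u_s)\,ds\le2\sqrt{C_0}\;t\,\|H^{M/2}g\|^2\le Ct\,\|H^{M/2}f\|^2 .\qquad∎$$

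*Proof of Proposition 2.2.* Condition (E1) is immediate. We prove (E2) in two steps.

*Step 1: A current between energy levels.* We claim that for each $M$ there is a smooth vector field $Y$ with
$$Y^*1\ge\tfrac12H^{-M}\ \text{ outside a compact set},\qquad|\partial^\gamma Y|\le C_{\gamma,M}\,H^{K_\gamma-M}\ \text{ for all }\gamma, \tag{3.6}$$
where the exponents $K_\gamma$ *do not depend on $M$*.

Choose $K_0$ such that $|\nabla H|\le CH^{K_0}$ everywhere and $|\nabla H|\ge H^{-K_0}$ for large $H$. For integers $k\ge k_0$, with $k_0$ large, put $\varepsilon_k=k^{-K_0-1}$. Suppose $H(z)\le k+1$. By the gradient bound and the compactness of the sublevel sets, the closed ball of radius $2\varepsilon_k$ about $z$ lies in $E$, and $|H-H(z)|\le1$ on it.

Let $\mathcal N_k$ be a maximal $\varepsilon_k$-separated subset of $\{k\le H\le k+1\}$. By (A1), its cardinality is polynomially bounded in $k$. For $a\in\mathcal N_k$, let $\gamma_a\colon[0,k/2]\to E$ solve
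$$\dot\gamma_a=-\frac{\nabla H}{|\nabla H|^2}(\gamma_a),\qquad\gamma_a(0)=a .$$
Then $H(\gamma_a(\sigma))=H(a)-\sigma$ and $|\dot\gamma_a|\le(k+1)^{K_0}$. Fix a smooth $\phi\ge0$ that is supported in the ball of radius $2$ and equals $1$ on the unit ball. Define
$$J_a(z)=-\int_0^{k/2}\phi\Big(\frac{z-\gamma_a(\sigma)}{\varepsilon_k}\Big)\dot\gamma_a(\sigma)\,d\sigma,\qquad Y=\sum_{k\ge k_0}k^{-M}e^{H-k}\sum_{a\in\mathcal N_k}J_a .$$

The field $J_a$ is supported in $\{k/2-1\le H\le k+2\}$. So at a given point only indices with $H-2\le k\le2H+2$ contribute, and for these $e^{H-k}\le e^2$. Each derivative of $J_a$ is polynomially bounded in $k$, and $H$ is moderate. This proves the second part of (3.6).

By the fundamental theorem of calculus,
$$Y^*1(z)=\sum_{k\ge k_0}k^{-M}e^{H(z)-k}\sum_{a\in\mathcal N_k}\Big[\phi\Big(\frac{z-a}{\varepsilon_k}\Big)-\phi\Big(\frac{z-\gamma_a(k/2)}{\varepsilon_k}\Big)\Big].$$
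For $k=\lfloor H(z)\rfloor$, some $a\in\mathcal N_k$ lies within $\varepsilon_k$ of $z$. Hence the positive terms sum to at least $H^{-M}$. A negative term is nonzero only if $H\le k/2+2$, and then $e^{H-k}\le e^{4-H}$. So the negative terms sum to $O(H^Ke^{-H})$, and (3.6) follows.

*Step 2: Expanding the brackets.* By (E3), $Y=\sum_{X\in\mathcal B_r}a_XX$. Each $a_X$ is a combination of the components of $Y$ with fixed moderate coefficients. Hence
$$Y^*1=\sum_{X\in\mathcal B_r}X^*a_X .$$
Expanding commutators and taking adjoints, we write each $X^*$ as a linear combination of words $X_{i_1}^*\cdots X_{i_k}^*$ with $1\le k\le r$. Collecting the words by their first letter gives
$$Y^*1=\sum_{i=0}^mX_i^*\psi_i .$$
Each $\psi_i$ is obtained from $Y$ by a differential operator of order at most $r-1$, whose coefficients are moderate and independent of $M$. So the $\psi_i$ are moderate, and by (3.6) there is $K_1$, independent of $M$, with
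$$|\psi_i|+|X_i\psi_0|\le C_MH^{K_1-M},\qquad0\le i\le m .$$
If $M\ge2K_1$, then $\psi_0$ is bounded and the quadratic terms in (E2) are $O(H^{-M})$. Now (E2) follows from (3.6). ∎

*Proof of Theorem 2.3.* Let $g$ be continuous and tame on $E$. Then $R\mapsto\max_{\{H\le R\}}|g|$ is tame, so $|g|\le CH^K$ by (T2). Thus every smooth tame function is moderate. Applied to the Euclidean coordinates, the same bound gives polynomial volume growth. This proves (A).

The critical values of $H$ form a tame set, which is null by Sard's theorem. By (T1) it is finite. So $1/|\nabla H|$ is continuous and tame on $\{H\ge R_0\}$ for some $R_0$, and the argument above bounds it by a power of $H$.

Let $\mathcal G_r=\sum_{X\in\mathcal B_r}XX^{T}$. We claim that for every tame $S\subset E$ there is $r$ such that $\det\mathcal G_r>0$ on $S$. We use induction on $\dim S$, the empty set being trivial. The matrices $\mathcal G_r$ increase with $r$, so by (T3) we may assume that $S$ is a connected real-analytic manifold. By (E1), some $\det\mathcal G_r$ does not vanish identically on $S$. By analyticity, its zero set has empty interior in $S$ and hence smaller dimension. The induction hypothesis applies to that zero set and proves the claim.

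Take $S=E$. Then $\mathcal G_r^{-1}$ is smooth and tame, hence moderate, and
$$e_k=\sum_{X\in\mathcal B_r}\big(X\cdot\mathcal G_r^{-1}e_k\big)X$$
for each coordinate vector $e_k$. This is (E3). ∎

### 3.3. Proofs to Section 2.2 (The $N$-particle dynamics)

The generator of (2.2) has the form (A2) with
$$X_0=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v .$$
The fields $X_1,\dots,X_m$ are the components of $\sqrt\alpha\,\nabla_{v_j}$ for $j\in\mathcal T$.

Let $\mathcal P$ be the space of real trigonometric polynomials on $\mathbb T^d$ with mean zero and degree at most $N-1$ in each variable. Under (C1)′, convolution with $W$ is a bijection of $\mathcal P$.

**Lemma 3.4.** *Let $y_1,\dots,y_p\in\mathbb X$ be distinct, with $p\le N-1$, and let $\xi_1,\dots,\xi_p\in\mathbb R^d$. Each of the following conditions implies that all $\xi_l$ vanish.*

*(a) $\mathbb X=\mathbb T^d$ and $\sum_l\xi_l\cdot\nabla g(y_l)=0$ for all $g\in\mathcal P$.*

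*(b) (C1) or (C1)′ holds, and $y\mapsto\sum_l\xi_l\cdot\nabla W(y-y_l)$ is constant on its domain.*

*Proof.* (a) The function $\varsigma(y)=\sum_{b=1}^d\big(1-\cos(2\pi y^{(b)}/\ell)\big)$ vanishes only at $0$, and it does so to second order. Up to an additive constant,
$$g(y)=\sin\big(2\pi(y-y_l)^{(b)}/\ell\big)\prod_{l'\ne l}\varsigma(y-y_{l'})$$
belongs to $\mathcal P$. Its gradient vanishes at $y_{l'}$ for $l'\neq l$, and at $y_l$ it is a nonzero multiple of $e_b$. Hence $\xi_l^{(b)}=0$.

(b) Assume (C1) and $\xi_l\ne0$. At $y=y_l+\rho\,\xi_l/|\xi_l|$ the function equals $|\xi_l|\varphi'(\rho)+O(1)$, which is unbounded as $\rho\to0$. Under (C1)′, integrate the function against an arbitrary $\zeta\in\mathcal P$ and use (a) with $g=W*\zeta$. ∎

**Proposition 3.5.** *Assume (C0) and either (C1) or (C1)′. Then the hypotheses of Theorem 2.3 hold.*

*Proof.* The data are real-analytic and tame, and $H$ has compact sublevel sets. The collision set has codimension $d\ge2$, so $E$ is connected. Since $X_0H=0=\operatorname{div}X_0$, we have $X_0^*=-X_0$.

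The inequality $LH=\alpha\sum_{j\in\mathcal T}(d-|v_j|^2)\le C$ rules out explosion. Replace each $X_i$, including $X_0$, by $\chi_RX_i$. Because $X_0\chi_R=0$, the resulting generator is again of the form (A2). Its coefficients are smooth and compactly supported, so its diffusion preserves $\mu$. Letting $R\to\infty$ gives (S).

It remains to prove (E1). The linear span of $\bigcup_r\mathcal B_r$ is an ideal in the Lie algebra generated by $X_0,\dots,X_m$. It contains the components of $\nabla_{v_1}$ and of $[\nabla_{v_1},X_0]=\nabla_{x_1}$. Commuting $X_0$ repeatedly with the latter, we see that it also contains
$$-\partial_{x_1}^\gamma\nabla_{x_1}\Phi\cdot\nabla_{v_1}+\sum_{j\ge2}\partial^\gamma\nabla W(x_1-x_j)\cdot\nabla_{v_j},\qquad|\gamma|\ge1. \tag{3.7}$$

Fix $x$. Suppose that $(\xi_j)_{j\ge2}$ is orthogonal to the $(v_2,\dots,v_N)$-components of all the fields (3.7). Then every derivative of positive order of
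$$y\mapsto\sum_{j\ge2}\xi_j\cdot\nabla W(y-x_j)$$
vanishes at $y=x_1$. This function is real-analytic on a connected domain, so it is constant. Lemma 3.4(b) gives $\xi=0$.

Thus the velocity directions at our point are spanned by fields of the form $b(x)\cdot\nabla_v$ that belong to the ideal. The bracket $[b\cdot\nabla_v,X_0]$ equals $b\cdot\nabla_x$ plus a field in the velocity directions. So the position directions are spanned as well. ∎

Theorem 2.5 follows from Proposition 3.5 and Theorem 2.3. For Theorem 2.6 we construct almost invariant states of high energy.

**Lemma 3.6.** *Under the assumptions of Theorem 2.6, for every large $\lambda$ there is $f_\lambda\in C_c^\infty(E)$, supported in $\{\lambda^2\le H\le2\lambda^2\}$, such that*
$$\|f_\lambda\|=1,\qquad\|f_\lambda\|_\infty\le e^{\lambda^2},\qquad\|X_0f_\lambda\|\le C\lambda^{-4},\qquad\mathcal E(f_\lambda)\le C\lambda^{-2}.$$

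*Proof. Step 1: The fast variable.* Let $\mathbf e\in\mathbb R^{dN}$ be the unit vector that translates all particles outside $\mathcal T$ together along the first axis and leaves the others fixed. The flow $x\mapsto x+\theta\mathbf e$ is periodic. Write $\partial_\theta=\mathbf e\cdot\nabla_x$, and denote the average over a period by a bar. Put
$$w=\mathbf e\cdot v,\qquad v^\perp=v-w\mathbf e,\qquad h=\tfrac12|v^\perp|^2+\Phi,$$
so that $H=\frac12w^2+h$. Let $\Omega$ be the set of those $(x,v^\perp)$ whose orbit avoids the singularities of $\Phi$. It is open, and it is nonempty because $d\ge2$.

Consider a singular pair with exactly one particle in $\mathcal T$. Let $b$ be the distance between its two particles in the last $d-1$ coordinates. For small $b$, its averaged potential is at least $cb^{1-s}$, and $s>1$. The potentials of all other singular pairs are invariant under the flow. Hence $\bar h$ has compact sublevel sets in $\Omega$, and every derivative of $h$ is bounded by a power of $\bar h$.

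Let $\mathcal S$ be the algebra of smooth functions on $\Omega$ that are moderate with respect to $\bar h$. It contains $h$. It is stable under averaging, and under the mean zero primitive $\partial_\theta^{-1}$ of functions with average zero.

*Step 2: An adiabatic invariant.* Put $\{F,G\}=\nabla_vF\cdot\nabla_xG-\nabla_xF\cdot\nabla_vG$. Then $X_0=\{H,\cdot\}$ and $\{\frac12w^2,\cdot\}=w\partial_\theta$. For $k\in\mathbb Z$, let $\mathcal F_k$ be the space of formal series $\sum_{j\ge k}w^{-j}a_j$ with $a_j\in\mathcal S$. We have $\{\mathcal F_k,\mathcal F_l\}\subset\mathcal F_{k+l}$. So for $G\in\mathcal F_1$, the map $\exp\{G,\cdot\}$ is a Poisson automorphism of these series that preserves each $\mathcal F_k$.

Suppose that for some $k\ge0$ we have transformed $H$ into
$$\tfrac12w^2+n+w^{-k}a\pmod{\mathcal F_{k+1}},\qquad n\in\mathcal F_0,\quad\partial_\theta n=0,\quad a\in\mathcal S .$$
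For $k=0$ this holds with $n=0$ and $a=h$. Take $G=w^{-k-1}\partial_\theta^{-1}(a-\bar a)$. Since $\{G,\frac12w^2\}=-w^{-k}(a-\bar a)$, the map $\exp\{G,\cdot\}$ replaces $a$ by $\bar a$ modulo $\mathcal F_{k+1}$.

After four steps we have an automorphism $\mathcal U$ with
$$\mathcal UH\in\tfrac12w^2+n+\mathcal F_4,\qquad\partial_\theta n=0,\qquad n\in\bar h+\mathcal F_1 .$$
Thus $\{\mathcal UH,n\}\in\mathcal F_4$, and so $\{H,\mathcal U^{-1}n\}\in\mathcal F_4$. Also $\{H,\mathcal F_5\}\subset\mathcal F_4$. Truncating $\mathcal U^{-1}n$ therefore gives a function
$$I=\bar h+\sum_{k=1}^4w^{-k}a_k,\quad a_k\in\mathcal S,\qquad\text{with}\qquad|X_0I|\le Cw^{-4}\bar h^K\quad\text{for }w\ge1. \tag{3.8}$$
The difference $h-\bar h$ depends only on $x$, and $w$ does not depend on $v_j$ for $j\in\mathcal T$. Hence
$$|\nabla_{v_j}(H-I)|\le Cw^{-1}\bar h^K\qquad\text{for }j\in\mathcal T,\ w\ge1. \tag{3.9}$$

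*Step 3: The state.* Take $0\ne\chi\in C_c^\infty((1,2))$, and $\eta\in C_c^\infty((-2,2))$ with $\eta=1$ on $[0,1]$. On $\Omega\times\{w>0\}$ set
$$f_\lambda=c_\lambda\,\chi(H/\lambda^2)\,\eta(\bar h/\lambda^\varepsilon)\,e^{(H-I)/2}.$$
Extend it by zero, and choose $c_\lambda>0$ so that $\|f_\lambda\|=1$. Fix $\varepsilon>0$ small. Then for large $\lambda$ we have $h\le\lambda$, $\lambda\le w\le2\lambda$ and $|I-\bar h|\le1$ on the support. In particular $f_\lambda\in C_c^\infty(E)$.

On the support, the density of $e^{H-I}\mu$ is comparable to $e^{-\bar h}$. For each $(x,v^\perp)$ with $\bar h\le2\lambda^\varepsilon$, the integral of $\chi(H/\lambda^2)^2$ over $w>0$ is comparable to $\lambda$. Hence $c_\lambda^2\asymp\lambda^{-1}$, which gives the bound on $\|f_\lambda\|_\infty$.

Every power of $\bar h$ is integrable against $e^{-\bar h}$ on $\Omega$. Terms in which a derivative falls on $\eta$ are supported in $\{\bar h\ge\lambda^\varepsilon\}$, so their norms decay faster than any power of $\lambda$. For the other terms we use (3.8), (3.9), the identity $X_0H=0$, and the bound $|\nabla_{v_j}\chi(H/\lambda^2)|\le C\lambda^{-2}\bar h^{1/2}$ for $j\in\mathcal T$. This proves the last two estimates. ∎

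*Proof of Theorem 2.6.* Write $f=f_\lambda$. We first suppose that (C1) or (C1)′ holds, so that Section 3.1 applies by Proposition 3.5.

Choose a continuous $g\colon E\to[0,1]$ with $g=1$ on $\{H\ge\lambda^2\}$ and $g=0$ on $\{H\le\lambda^2-1\}$. Then $\mu(g)\le e^{-\lambda^2/2}$ for large $\lambda$. Put $u_t=P_tg+e^{-\lambda^2}$, so that $|\log u_t|\le\lambda^2$. Since $-X_i(f^2/u)\,X_iu\ge-|X_if|^2$, we obtain
$$\frac d{dt}\mu(f^2\log u_t)=-2\mu(fX_0f\,\log u_t)-\sum_{i\ge1}\mu\big(X_i(f^2/u_t)\,X_iu_t\big)\ge-2\lambda^2\|X_0f\|-\mathcal E(f)\ge-\frac{C_1}{\lambda^2}.$$
At $t=0$ the integral is nonnegative. Jensen's inequality gives
$$\mu(f^2u_t)\ge e^{-C_1t/\lambda^2}. \tag{3.10}$$
Given a large $t$, define $\lambda$ by $\lambda^4=4C_1t$. Then
$$e^{2\lambda^2}\|P_tg-\mu(g)\|_{L^1(\mu)}\ge\mu(f^2P_tg)-\mu(g)\ge e^{-\lambda^2/4}-e^{-\lambda^2}-e^{-\lambda^2/2}\ge e^{-\lambda^2}.$$
This proves the first assertion.

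For the second, (3.2) gives $\int_0^\infty\mathcal E(P_\sigma f)\,d\sigma\le\frac12$. Differentiating $(f,P_\sigma f)$ and using the Cauchy–Schwarz inequality, we get
$$1-(f,P_sf)\le s\|X_0f\|+\sqrt{s\,\mathcal E(f)/2}. \tag{3.11}$$
For small $c>0$, the right side is at most $\frac14$ whenever $s\le t:=c\lambda^2$. Also $\mu(f)^2\le\mu(H\ge\lambda^2)\le\frac14$. So at this time $t$ the square of the left side of (2.1) is at least $\frac12$. The square of the right side is at most $C\lambda^{2M-2}$. Letting $\lambda\to\infty$ shows that (2.1) requires $M\ge1$.

Finally, let $W$ be real-analytic without satisfying (C1)′. Conditions (A) and (S) and Lemma 3.6 still hold. Take $g$ smooth, and derive (3.10) and (3.11) for the truncated diffusions from the proof of Proposition 3.5, with $R>2\lambda^2$. Their semigroups preserve $C_c^\infty(E)+\mathbb R$, so the computations need no hypoellipticity. Both inequalities pass to the limit $R\to\infty$, and the rest of the proof is unchanged. ∎

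### 3.4. Proofs to Section 2.3 (The soft Brownian particle)

Under (C1)′ with $\mathcal T=\{1\}$, no singular potential acts between $\mathcal T$ and its complement. So Theorem 2.6 gives the optimality statements of Theorem 2.8. By Proposition 3.5 and Theorems 2.1 and 2.3, it remains to verify (E2) with $M=1$. The idea is that particle 1 observes the momentum field of the fluid, which collisions leave almost unchanged. A virial inequality controls the energy that this field does not see.

Write $x'=(x_2,\dots,x_N)$ and $v'=(v_2,\dots,v_N)$. In this section the particle indices $i,j,k$ run from $2$ to $N$. For an $\mathbb R^d$-valued function $G$ put $\nabla^*G=v_1\cdot G-\operatorname{div}_{v_1}G$. Let $\mathcal R$ be the vector space of all functions
$$X_0\psi+\nabla^*G,\qquad\psi,G\text{ moderate},\qquad|\psi|+|G|\le CH^{3/2},\qquad|\nabla_{v_1}\psi|\le CH. \tag{3.12}$$
For a function $F\ge0$ on $E$ define
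$$\mathfrak p(F)=\inf\{\eta>0:\ F\le r+\eta H+C\text{ on }E\text{ for some }r\in\mathcal R\text{ and }C<\infty\}.$$
The functional $\mathfrak p$ is monotone, subadditive and positively homogeneous, and $\mathfrak p(H)\le1$. The inequality $\sqrt{HF}\le\eta H+F/\eta$ gives
$$\mathfrak p(\sqrt{HF})\le2\sqrt{\mathfrak p(F)}. \tag{3.13}$$
We will show that $\mathfrak p(H)=0$. Since $\nabla^*v_1=|v_1|^2-d$, we already have $\mathfrak p(|v_1|^2)=0$.

*Step 1: Collisions.* For small $\delta>0$ put
$$D_\delta=\sum_{i<j}|v_i-v_j|^2\,\mathbf 1_{\{|x_i-x_j|\le\delta\}}.$$
We claim that
$$\mathfrak p(D_\delta)\le C\delta,\qquad\mathfrak p(\Phi)=0, \tag{3.14}$$
with $C$ independent of $\delta$.

Let $\chi_0$ be a fixed smooth even function that equals $1$ near $0$ and is supported in $\{|y|<\ell/2\}$. Put $a_\delta(y)=\delta\sqrt{\delta^2+|y|^2}\,\chi_0(y)$. On the ball where $\chi_0=1$, its Hessian is at least $\delta^3(\delta^2+|y|^2)^{-3/2}$. Hence, as quadratic forms on the whole torus,
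$$\nabla^2a_\delta(y)\ge\tfrac13\mathbf 1_{\{|y|\le\delta\}}-C\delta. \tag{3.15}$$
Set $b(y)=\sum_j\nabla a_\delta(y-x_j)$ and
$$\psi=\sum_iv_i\cdot b(x_i)=\sum_{i<j}\nabla a_\delta(x_i-x_j)\cdot(v_i-v_j).$$
Then $X_0\psi\in\mathcal R$, and
$$X_0\psi=\sum_{i<j}(v_i-v_j)\cdot\nabla^2a_\delta(x_i-x_j)(v_i-v_j)-\sum_{i<k}\nabla V(x_i-x_k)\cdot\big(b(x_i)-b(x_k)\big)+O(1).$$

The first sum is at least $\frac13D_\delta-C\delta H$. In the second sum, pairs with $\rho=|x_i-x_k|\ge\delta$ contribute $O(C_\delta)$, and their potential energy is $O(C_\delta)$.

Let $\rho<\delta$. We integrate (3.15) along the segment from $x_k$ to $x_i$, keeping the positive part for the term $j=k$ of $b$. For small $\delta$ this gives
$$(x_i-x_k)\cdot\big(b(x_i)-b(x_k)\big)\ge\big(\tfrac13-CN\delta\big)\rho^2\ge\tfrac14\rho^2 .$$
Also $-\rho\varphi'(\rho)\ge\frac s2\varphi(\rho)>0$ for small $\rho$. So such a pair contributes at least $\frac s8V(x_i-x_k)-C$ to $X_0\psi$. Altogether
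$$X_0\psi\ge c\,(D_\delta+\Phi)-C\delta H-C_\delta,$$
with $c$ and $C$ independent of $\delta$. This proves (3.14).

*Step 2: Averaging over the position of particle 1.* The force $\nabla V$ is odd and satisfies $|y||\nabla V(y)|\le C(1+V(y))$. The forces $\nabla U$ and $\nabla W$ are bounded. So every $b\in C^1(\mathbb T^d;\mathbb R^d)$ satisfies
$$\Big|\sum_jb(x_j)\cdot\nabla_{x_j}\Phi\Big|\le C\|b\|_{C^1}\,\Phi. \tag{3.16}$$
Let $\mathcal Q$ be the space of functions
$$q=\sum_{i,j}v_i\cdot A(x_i,x_j;x)\,v_j,\qquad A\in C^\infty\big((\mathbb T^d)^{N+2};\mathbb R^{d\times d}\big).$$
At a fixed point $(x,v)$ we have $\nabla_{v_i}q=b(x_i)$, where
$$b(y)=\sum_j\big(A(y,x_j;x)+A(x_j,y;x)^T\big)v_j .$$
Hence (3.16) gives $|X_0q|\le CH^{3/2}$.

Put $\Phi_1=U(x_1)+\sum_jW(x_1-x_j)$, and define
$$\mathcal Z(x')=\int e^{-\Phi_1}\,dx_1,\qquad\Pi q=\mathcal Z^{-1}\int q\,e^{-\Phi_1}\,dx_1 .$$
We claim that
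$$q-\Pi q\in\mathcal R\qquad\text{for all }q\in\mathcal Q. \tag{3.17}$$
Let $\Xi=e^{\Phi_1}\nabla_{x_1}\Delta_{x_1}^{-1}\big(e^{-\Phi_1}(q-\Pi q)\big)$. These operations act only on the coefficient $A$, and $\Phi_1$ is smooth on the whole torus. So the components of $\Xi$ lie in $\mathcal Q$. Therefore $\psi=v_1\cdot\Xi$ and $G=-X_0\Xi$ satisfy (3.12). As $\Xi$ does not depend on $v_1$, we have $\operatorname{div}_{v_1}(X_0\Xi)=\operatorname{div}_{x_1}\Xi$. Thus
$$X_0\psi+\nabla^*G=\operatorname{div}_{x_1}\Xi-\nabla_{x_1}\Phi_1\cdot\Xi=q-\Pi q .$$

*Step 3: The momentum field.* For $g\in\mathcal P$ put $J_g=\sum_jv_j\cdot\nabla g(x_j)$. We claim that
$$\mathfrak p(J_g^2)=0. \tag{3.18}$$

Take a smooth $\vartheta\colon\mathbb T^d\to[0,1]$ with $\vartheta(0)=1$ and support in $\{|y|\le\delta\}$. Define
$$\bar v_i=\frac{\sum_j\vartheta(x_j-x_i)\,v_j}{\sum_k\vartheta(x_k-x_i)},\qquad\Sigma=\sum_iv_i\cdot\nabla^2g(x_i)\,\bar v_i .$$
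The denominator is at least $1$. Extending $t\mapsto1/t$ smoothly from $[1,\infty)$ to $\mathbb R$, we see that $\Sigma\in\mathcal Q$. Since $|v_i-\bar v_i|^2\le D_\delta$, (3.16) gives
$$|X_0J_g-\Sigma|\le C\big(\sqrt{HD_\delta}+\Phi\big).$$

Choose $\zeta\in\mathcal P$ with $W*\zeta=g$, and set
$$\psi=e^{\Phi_1}\zeta(x_1)\,J_g,\qquad q=e^{\Phi_1}\zeta(x_1)\big(\Sigma+J_g\;v'\cdot\nabla_{x'}\Phi_1\big).$$
Then $X_0\psi\in\mathcal R$ and $q\in\mathcal Q$. With $C$ independent of $\delta$,
$$|X_0\psi-q|\le C\big(\sqrt{HD_\delta}+\Phi+\sqrt H\,|v_1|\big). \tag{3.19}$$

Neither $\Sigma$ nor $J_g$ depends on $x_1$. Moreover $\int\zeta=0$ and $\int\zeta(x_1)\nabla_{x_j}\Phi_1\,dx_1=\nabla g(x_j)$. Hence $\Pi q=J_g^2/\mathcal Z$, that is,
$$J_g^2/\mathcal Z=\big[X_0\psi-(q-\Pi q)\big]+(q-X_0\psi).$$
The term in square brackets lies in $\mathcal R$ by (3.17), and $\mathcal Z$ is bounded. So (3.13), (3.14) and (3.19) give $\mathfrak p(J_g^2)\le C\sqrt\delta$. Letting $\delta\to0$ proves (3.18).

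*Step 4: The kinetic energy of the fluid.* Let $\mathcal J=\sum_gJ_g^2$, where $g$ runs through a basis of $\mathcal P$. Put
$$\widetilde D=\sum_{i<j}|v_i-v_j|^2\,\vartheta(x_i-x_j)\le D_\delta .$$
Both functions are continuous on the compact set $(\mathbb T^d)^{N-1}\times\{|v'|=1\}$, where we now allow positions to coincide.

Suppose $\mathcal J=0$ at a point of this set. By Lemma 3.4(a), the velocities in each group of coinciding particles sum to zero. For such a group of size $n$ we have $\sum_{i<j}|v_i-v_j|^2=n\sum_i|v_i|^2$. Therefore $\widetilde D\ge1$ at that point.

It follows that $\mathcal J$ has a positive lower bound on $\{\widetilde D\le\frac12\}$. By homogeneity,
$$|v'|^2\le C_\delta\,\mathcal J+2D_\delta .$$
Now (3.14) and (3.18) give $\mathfrak p(|v'|^2)\le C\delta$ for all small $\delta$. Together with $\mathfrak p(|v_1|^2)=\mathfrak p(\Phi)=0$, this proves $\mathfrak p(H)=0$.

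*Step 5: The multipliers.* Since $\mathfrak p(H)=0$, some element of $\mathcal R$ is at least $\frac12H-C$. Add to it a small multiple of
$$\nabla^*(Hv_1)\ge H|v_1|^2-(d+2)H .$$
We obtain $\psi$ and $G$ as in (3.12) such that, outside a compact set,
$$X_0\psi+\nabla^*G\ge cH\,(1+|v_1|^2).$$
Set $\psi_0=-H^{-2}\psi$ and $(\psi_1,\dots,\psi_d)=\alpha^{-1/2}H^{-2}G$. Since $X_0H=0$, for large $H$ we have
$$\sum_{l=0}^dX_l^*\psi_l=\frac{X_0\psi+\nabla^*G}{H^2}+\frac{2\,v_1\cdot G}{H^3}\ \ge\ c\,\frac{1+|v_1|^2}{H}-C\,\frac{|v_1|}{H^{3/2}}\ \ge\ \frac{c}{2H}.$$
By (3.12), $\psi_0$ is bounded and $\psi_l^2+|X_l\psi_0|^2\le C/H$ for $1\le l\le d$. This is (E2) with $M=1$, and Theorem 2.8 is proved. ∎

## References

[AAMN24] D. Albritton, S. Armstrong, J.-C. Mourrat, M. Novack. Variational methods for the kinetic Fokker–Planck equation. *Anal. PDE* 17, 2024.

[BGH21] F. Baudoin, M. Gordina, D. P. Herzog. Gamma calculus beyond Villani and explicit convergence estimates for Langevin dynamics with singular potentials. *Arch. Ration. Mech. Anal.* 241, 2021.

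[CE16] N. Cuneo, J.-P. Eckmann. Non-equilibrium steady states for chains of four rotors. *Comm. Math. Phys.* 345:185–221, 2016.

[CEHR18] N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet. Non-equilibrium steady states for networks of oscillators. *Electron. J. Probab.* 23, 2018.

[CEP15] N. Cuneo, J.-P. Eckmann, C. Poquet. Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors. *Nonlinearity* 28:2397–2421, 2015.

[CG10] F. Conrad, M. Grothaus. Construction, ergodicity and rate of convergence of $N$-particle Langevin dynamics with singular potentials. *J. Evol. Equ.* 10:623–662, 2010.

[CGP26] Z.-Q. Chen, M. Grothaus, O. Pfohl. Hypocoercivity for Hamiltonian diffusions with singular drift. arXiv:2607.02777, 2026.

[CHSG22] E. Camrud, D. P. Herzog, G. Stoltz, M. Gordina. Weighted $L^2$-contractivity of Langevin dynamics with singular potentials. *Nonlinearity* 35, 2022.

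[CP17] N. Cuneo, C. Poquet. On the relaxation rate of short chains of rotors interacting with Langevin thermostats. *Electron. Commun. Probab.* 22, 2017.

[DM96] L. van den Dries, C. Miller. Geometric categories and o-minimal structures. *Duke Math. J.* 84:497–540, 1996.

[DMS15] J. Dolbeault, C. Mouhot, C. Schmeiser. Hypocoercivity for linear kinetic equations conserving mass. *Trans. Amer. Math. Soc.* 367, 2015.

[DV75] M. D. Donsker, S. R. S. Varadhan. Asymptotic evaluation of certain Markov process expectations for large time, I. *Comm. Pure Appl. Math.* 28:1–47, 1975.

[EH00] J.-P. Eckmann, M. Hairer. Non-equilibrium statistical mechanics of strongly anharmonic chains of oscillators. *Comm. Math. Phys.* 212:105–164, 2000.

[EPR99] J.-P. Eckmann, C.-A. Pillet, L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. *Comm. Math. Phys.* 201:657–697, 1999.

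[Gro86] M. Gromov. *Partial Differential Relations*. Springer, 1986.

[GS15] M. Grothaus, P. Stilgenbauer. A hypocoercivity related ergodicity method with rate of convergence for singularly distorted degenerate Kolmogorov equations and applications. arXiv:1506.04386, 2015.

[GW19] M. Grothaus, F.-Y. Wang. Weak Poincaré inequalities for convergence rate of degenerate diffusion processes. *Ann. Probab.* 47, 2019.

[HeM19] D. P. Herzog, J. C. Mattingly. Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials. *Comm. Pure Appl. Math.* 72, 2019.

[HM09] M. Hairer, J. C. Mattingly. Slow energy dissipation in anharmonic oscillator chains. *Comm. Pure Appl. Math.* 62:999–1032, 2009.

[Hör67] L. Hörmander. Hypoelliptic second order differential equations. *Acta Math.* 119:147–171, 1967.

[LM20] Y. Lu, J. C. Mattingly. Geometric ergodicity of Langevin dynamics with Coulomb interactions. *Nonlinearity* 33, 2020.

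[RT02] L. Rey-Bellet, L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. *Comm. Math. Phys.* 225:305–329, 2002.

[RW01] M. Röckner, F.-Y. Wang. Weak Poincaré inequalities and $L^2$-convergence rates of Markov semigroups. *J. Funct. Anal.* 185:564–603, 2001.

[Vil09] C. Villani. Hypocoercivity. *Mem. Amer. Math. Soc.* 202(950), 2009.
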